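\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\pa}{\partial}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\eop}{\hfill$\Box$\medskip}
\newcommand{\case}[1]{\subsubsection*{\underline{#1}}}

\begin{document}
\title{First order ODEs, Symmetries and Closed Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A decision procedure is given for the solvability in closed form of
$y'=\Psi(x,y)$, where $\Psi$ is a rational function with algebraic
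coefficients. Closed form is meant in a wide sense: quadratures, solutions of
linear differential equations, composition and implicit definition may be
nested in any way. We prove that an ODE with even one transcendental solution
of this kind is solved by a second order linear system, which is determined by
one rational function $S(x,y)$. We then compute a bound for the degree of $S$.
When no $S$ exists, allowing the solutions of other first order ODEs as new
special functions helps only if one of those ODEs is the given one after an
algebraic change of variables. The procedure does not detect isolated
algebraic solutions of an unsolvable ODE.
\end{abstract}

\section{Introduction}

Every first order ODE
\begin{equation}\label{ode}
y'=\Psi(x,y)
\end{equation}
has Lie symmetries, but finding one is in general as hard as solving the ODE.
Symmetry solvers therefore prescribe the shape of the infinitesimals.
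Cheb-Terrab and Kolokolnikov \cite{CK} took
$[\xi=a(x),\ \eta=b(x)y+c(x)]$, determined these symmetries by quadratures
whenever $\Psi_{yyy}\neq0$, and observed that they occur in most of Kamke's
solvable examples. Other ODEs, among them several Abel classes \cite{CR}, are
solved only implicitly and with the help of special functions.

When all such methods fail, the failure proves nothing. A better ansatz, or a
more liberal notion of closed form, might still succeed. One would like to have
a single class of ODEs with three properties:
\begin{itemize}
\item it consists exactly of the ODEs that can be solved, explicitly or
implicitly, with quadratures and the special functions of linear equations;
\item it contains every ODE that a symmetry ansatz with finitely many arbitrary
functions of $x$ can reach;
\item membership can be decided, with no degree bound supplied by the user.
\end{itemize}
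This paper shows that, for rational $\Psi$, the ODEs for which the linear
equation
\begin{equation}\label{S}
S_x+\Psi\,S_y+2\,\Psi_y\,S+\Psi_{yyy}=0
\end{equation}
has a rational solution $S(x,y)$ form such a class.

The class itself is known. Its members are the transversely projective
foliations, also called the ODEs with a Riccati first integral. Casale
\cite{Ca} proved that they are the ODEs with a differentially algebraic first
integral, and the second property is essentially his theorem. His result
extends those of Prelle and Singer \cite{PS} and Singer \cite{Si} on elementary
and Liouvillian integrals.

Our contribution concerns the other two properties. For individual solutions,
the theories of Singer \cite{Si}, Nishioka \cite{Ni} and Umemura \cite{Um} work
with towers of differential fields, which do not allow for inverse functions or
implicit systems. The theorems of Ax \cite{Ax} and of Bl\'azquez-Sanz, Casale,
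Freitag and Nagloo \cite{BCFN} allow arbitrary arguments, but they concern
equations with a finite-dimensional structure group. On the algorithmic side,
Ch\`eze and Combot \cite{CC} compute Riccati first integrals of degree below a
given bound. Computing such a bound is left open there; see also \cite{DM}.
Cousin, Lins Neto and Pereira \cite{CLP} obtained one for ODEs with a
Liouvillian but no rational first integral.

In sec.~\ref{closed} we define closed forms, prove that (\ref{S}) is the exact
criterion for their existence, and give examples. In sec.~\ref{riccati} we
bound the degree of $S$, which turns the criterion into an algorithm. The last
section states what remains undecided.

\section{Closed forms and symmetries}\label{closed}

Throughout, $K=\C(x,y)$, $\Psi\in K$, and
\[
v=\pa_x+\Psi\,\pa_y,\qquad \omega=dy-\Psi\,dx .
\]
Functions of one variable are meromorphic germs, and we freely pass to a nearby
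base point. If $y(x)$ is a transcendental solution of (\ref{ode}), then
$\C(x,y(x))$ is a copy of $K$ on which $d/dx$ acts as $v$. A symmetry
$[\xi,\eta]$ is non-trivial when its characteristic $Q=\eta-\xi\Psi$ is not
zero. The determining PDE is $v(Q)=\Psi_yQ$.

Let $\cS$ be any set of first order ODEs with rational right-hand sides. We
regard their solutions as new special functions. Let $\cC(\cS)$ be the smallest
class of functions that contains the constants, $x$ and these solutions, and is
closed under the following operations.
\begin{enumerate}
\item[(a)] Differentiation, rational operations, and solving algebraic
equations.
\item[(b)] Solving a linear ODE whose coefficients are in the class.
\item[(c)] Solving for $u=(u_1(x),\dots,u_n(x))$ a system
\[
P_k(x,u,g_1,\dots,g_m)=0,\qquad k=1,\dots,n,
\]
where the $P_k$ are polynomials and the total Jacobian with respect to $u$ does
not vanish identically along the solution. Each $g_l$ is one of the following:
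\begin{itemize}
\item a member of the class, evaluated at $x$ or at some $u_i$;
\item a component of a solution of an integrable linear system $dW=MW$, where
$M$ is a matrix of rational 1-forms in $(x,u)$ whose poles do not contain the
solution curve.
\end{itemize}
\end{enumerate}
Operation (c) includes composition and inversion. A function has a {\it closed
form} if it is in $\cC(\emptyset)$. This class contains the Liouvillian,
hypergeometric, Heun, elliptic and modular functions, Lambert's function, and
all their compositions, inverses and primitives.

We call (\ref{ode}) {\it equivalent} to $du_2/du_1=\Phi(u_1,u_2)$ if an
algebraic change of variables $u_i=u_i(x,y)$, with non-zero Jacobian, turns
\begin{equation}\label{omega'}
\omega'=du_2-\Phi(u_1,u_2)\,du_1
\end{equation}
into a multiple of $\omega$.

\begin{theorem}\label{T1}
For $\Psi\in\C(x,y)$ the following are equivalent.
\begin{enumerate}
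\item[(i)] Equation (\ref{S}) has a rational solution.
\item[(ii)] Every solution of (\ref{ode}) has a closed form.
\item[(iii)] Some transcendental solution has a closed form, or all solutions
are algebraic.
\item[(iv)] There is a non-trivial symmetry whose characteristic satisfies a
non-zero algebraic ODE in the variable $y$, with coefficients in $K$.
\end{enumerate}
If these conditions fail, a transcendental solution of (\ref{ode}) belongs to
$\cC(\cS)$ if and only if (\ref{ode}) is equivalent to a member of $\cS$.
\end{theorem}

\pf We begin with the constructive statements. Equation (\ref{S}) is the
compatibility condition of the linear system
\begin{equation}\label{lin}
w_{yy}=-\tfrac12\,S\,w,\qquad w_x=-\Psi\,w_y+\tfrac12\,\Psi_y\,w .
\end{equation}
Its solutions satisfy $v(w)=\frac12\Psi_yw$. The quotient $I$ of two
independent solutions is therefore a first integral, and $S$ is the Schwarzian
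derivative $\{I,y\}$. Conversely, the Schwarzian of any non-constant first
integral satisfies (\ref{S}).

Assume (i). The function $Q=w^2$ is the characteristic of a symmetry and
satisfies $Q_{yyy}+2SQ_y+S_yQ=0$, which gives (iv). Given a transcendental
solution, choose $w$ with $w=0$ and $w_y=1$ at a general point of its graph.
Then $w$ vanishes along the graph, so $w(x,y)=0$ defines the solution by
operation (c). This gives (ii), and (ii) implies (iii). If all solutions are
algebraic, Darboux's theorem gives a rational first integral, whose Schwarzian
proves (i).

Suppose that (\ref{ode}) is equivalent to a member of $\cS$. Along a
transcendental solution we have $u_2=g(u_1)$, where $g$ solves that member.
Apply (c) to this equation and to the minimal polynomials of $u_1,u_2$ over
$K$, with unknowns $y,u_1,u_2$. The Jacobian is a non-zero multiple of
$\omega'(\pa_y)\ne0$, so $y\in\cC(\cS)$.

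It remains to show that, when (i) fails, (iv) fails too, and a transcendental
solution in $\cC(\cS)$ forces an equivalence with a member of $\cS$. For
$\cS=\emptyset$ the last statement also shows that (iii) implies (i). We prove
these facts in the next two subsections, {\it assuming there that (\ref{S}) has
no rational solution}. In particular, $v$ has no non-constant rational first
integral.

\subsection{Absence of symmetries in finitely generated fields}

The derivatives $f_n=\pa_y^nf$ of a first integral $f$ satisfy the linear
system
\begin{equation}\label{jets}
v(f_n)=-\sum_{i=1}^n\binom{n}{i}\,(\pa_y^i\Psi)\,f_{n+1-i},\qquad n\ge1 .
\end{equation}
The first lemma is a form of Casale's theorem \cite{Ca}. We give a short proof.

\begin{lemma}\label{Ljets}
Let $f_1\neq0,f_2,f_3,\dots$ solve (\ref{jets}) in an extension of the
differential field $(K,v)$. Then they are algebraically independent over $K$.
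\end{lemma}

\pf Let $J_k$ be the group of $k$-jets of invertible series
$\psi=\psi_1t+\psi_2t^2/2!+\cdots$ with constant coefficients. It acts by
composition on the solutions $\sum_{n\le k}f_nt^n/n!$ of the first $k$
equations, which form a torsor under it. Their differential Galois group is a
subgroup $G_k\subset J_k$. If $G_k=J_k$, then $K[f_1^{\pm1},f_2,\dots,f_k]$,
with indeterminates $f_n$, is a simple differential ring \cite[Ch.~1]{PuS}, and
the lemma follows.

The Lie algebra of $J_k$ has the basis $e_i=t^{i+1}\pa_t$, $0\le i<k$. Its
nilpotent radical is generated by $e_1$ and $e_2$, because
$[e_1,e_i]=(i-1)e_{i+1}$. So a subgroup of $J_k$ that maps onto $J_3$ is all of
$J_k$. Since $G_k$ maps onto $G_3$, it suffices to show that $G_3=J_3$.

Put $g=f_2/f_1$ and $S=f_3/f_1-\frac32g^2$. The first three equations become
\[
v(f_1)=-\Psi_yf_1,\qquad v(g)+\Psi_yg+\Psi_{yy}=0,\qquad
v(S)+2\Psi_yS+\Psi_{yyy}=0 .
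\]
None of them has a solution algebraic over $K$ (with $f_1\ne0$). Indeed, a
solution of the first gives the solution $\pa_y\log f_1$ of the second, and a
solution of the second gives the solution $g_y-\frac12g^2$ of the third. The
normalized trace of an algebraic solution of the third would be a rational
solution of (\ref{S}).

The group $J_3=\C^*\ltimes\C^2$ acts by
\[
(f_1,\,g,\,S)\mapsto(\lambda f_1,\ g+af_1,\ S+bf_1^2).
\]
As $f_1$ is transcendental, $G_3$ maps onto $\C^*$. After a conjugation it
contains the torus $a=b=0$. This torus acts on $a$ and $b$ with different
weights, so $G_3\cap\C^2$ is a coordinate subspace. If that subspace were
proper, $G_3$ would fix $g$ or $S$, which would then lie in $K$. Hence
$G_3=J_3$. \eop

If $Q$ is the characteristic of a non-trivial symmetry, then
$f_n=\pa_y^{n-1}(1/Q)$ solves (\ref{jets}). Lemma~\ref{Ljets} thus shows that
(iv) fails. We need the same conclusion for symmetries that live on a larger
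variety.

\begin{lemma}\label{Lsym}
Let $F\supset K$ be a finitely generated field over $\C$. Let
$\cW\subset\Der(F/\C)$ be an $F$-subspace that is closed under brackets, is
annihilated by $\omega$, and contains a derivation $D$ with $Dx=1$. If a
derivation $\xi$ of $F$ satisfies $[\xi,\cW]\subset\cW$, then $\omega(\xi)=0$.
\end{lemma}

\pf The derivation $D$ extends $v$. Subtracting $\xi(x)D$ from $\xi$, we may
assume that $\xi(x)=0$. Suppose that $a=\xi(y)=\omega(\xi)$ is not zero.

Let $\cW^0\subset\cW$ consist of the derivations that kill $x$, and therefore
kill $K$. The brackets $[\xi,D]$ and $[\xi,\eta]$, for $\eta\in\cW^0$, kill $x$
and so lie in $\cW^0$. Evaluating them on $y$ gives $Da=\Psi_ya$ and
$\eta(a)=0$. The derivation $\pa=\xi/a$ therefore extends $\pa_y$ and satisfies
\[
[\pa,\cW^0]\subset\cW^0,\qquad [D,\pa]\equiv-\Psi_y\,\pa \pmod{\cW^0}.
\]
Put $f_n=\pa^{n-1}(1/a)\in F$. The first relation shows that $\cW^0$ kills
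every $f_n$. The second then gives $Df_{n+1}=\pa(Df_n)-\Psi_yf_{n+1}$, and
(\ref{jets}) follows by induction. By Lemma~\ref{Ljets}, $F$ has infinite
transcendence degree, a contradiction. \eop

\subsection{Chains of differential forms}

Let $F$ be finitely generated over $\C$, and let $\Omega_F$ be its space of
K\"ahler differentials. Consider finite sets $\cA_1,\dots,\cA_m\subset\Omega_F$.
Write $\Omega_j$ for the $F$-span of $\cA_1\cup\dots\cup\cA_j$, with
$\Omega_0=0$. We call the sequence a {\it chain} if each step $\cA_j$ is of one
of two types.
\begin{itemize}
\item {\it Lie type}:
$d\alpha\in\Omega_j\wedge\Omega_j+\Omega_{j-1}\wedge\Omega_F$ for all
$\alpha\in\cA_j$.
\item {\it Type $\cS$}: $\cA_j$ consists of one form (\ref{omega'}), where the
ODE belongs to $\cS$ and $u_1,u_2\in F$ are algebraically independent.
\end{itemize}
Chains generalize the solvable structures of \cite{BH}, and the use of
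differentials to test a functional relation comes from Ax \cite{Ax}. A chain
remains a chain in any larger field, and two chains can be concatenated.

A chain in a field of germs containing $x$ is {\it complete} if its forms
vanish on $d/dx$ and, together with $dx$, span $\Omega_F$. In that case
$da\equiv a'\,dx$ modulo $\Omega_m$ for every $a\in F$. So $F$ is a
differential field, and $\Omega_m$ contains every form that vanishes on $d/dx$.

\begin{lemma}\label{Lchain}
Every function in $\cC(\cS)$ lies in a finitely generated field of germs that
has a complete chain.
\end{lemma}

\pf A transcendental solution of a member of $\cS$ requires one step of type
$\cS$. For a compositum we concatenate the chains, and an algebraic extension
requires no new forms. This settles (a).

For (b), adjoin a fundamental matrix $W$ of $W'=BW$, where $B$ has entries in
$F$. The matrix $\alpha=W^{-1}(dW-BW\,dx)$ satisfies
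\[
d\alpha+\alpha\wedge\alpha=-W^{-1}(dB\wedge dx)\,W .
\]
Since $dB\equiv B'dx$ modulo the earlier forms, the entries of $\alpha$ give a
step of Lie type, and the extended chain is complete.

For (c), let $F$ be generated by $x$, the $u_i$ and the following fields, and
concatenate the corresponding chains.
\begin{itemize}
\item For a member $g$ of the class evaluated at a non-constant $u_i$ (or at
$x$), take a field with a complete chain that contains $g$, and substitute
$u_i$ for the variable. This is an embedding of fields. A constant $u_i$
requires nothing.
\item For a system $dW=MW$, adjoin a fundamental matrix evaluated along the
solution curve. The entries of $\alpha=W^{-1}(dW-MW)$ give a step of Lie type,
since $d\alpha=-\alpha\wedge\alpha$.
\end{itemize}
All these forms vanish on $d/dx$. Modulo their span, $\Omega_F$ is generated by
$dx$ and the $du_i$, and each $dg_l$ is given by the usual chain rule.
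Differentiating $P_k=0$ and inverting the Jacobian shows that each $du_i$ is
congruent to a multiple of $dx$. So the chain is complete. \eop

\begin{lemma}\label{Lmain}
Let $\cA_1,\dots,\cA_m$ be a chain in a finitely generated field $F\supset K$,
with $\omega\in\Omega_m$ and $dx\notin\Omega_m$. Then $\omega$ is proportional
to the form $\omega'$ of a step of type $\cS$, and the corresponding $u_1,u_2$
define an equivalence between the two ODEs.
\end{lemma}

\pf Let $\cW_j\subset\Der(F/\C)$ be the annihilator of $\Omega_j$. For both
types of step, $d\Omega_j\subset\Omega_j\wedge\Omega_F$, so $\cW_j$ is closed
under brackets. Each $\cW_j$ contains a derivation with $Dx=1$. Let $j$ be the
least index with $\omega\in\Omega_j$. We write $L$ for the Lie derivative.

\case{Case $\cA_j$ of Lie type}

Choose $\alpha_1,\dots,\alpha_s\in\cA_j$ that give a basis of
$\Omega_j/\Omega_{j-1}$. Choose $\xi_1,\dots,\xi_s\in\cW_{j-1}$ dual to them.
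For $\eta\in\cW_j$, the form $L_\eta\alpha_l=i_\eta d\alpha_l$ lies in
$\Omega_{j-1}$. Hence
\[
\alpha_l([\eta,\xi_i])=\eta(\alpha_l(\xi_i))-(L_\eta\alpha_l)(\xi_i)=0 .
\]
Also $[\eta,\xi_i]\in\cW_{j-1}$, so $[\xi_i,\cW_j]\subset\cW_j$. By
Lemma~\ref{Lsym}, $\omega(\xi_i)=0$ for all $i$. This means that
$\omega\in\Omega_{j-1}$, contrary to the choice of $j$. So this case does not
occur.

\case{Case $\cA_j$ of type $\cS$}

Here $\Omega_j=F\omega'\oplus\Omega_{j-1}$, and $\omega=a\,\omega'+\beta$ with
$a\ne0$ and $\beta\in\Omega_{j-1}$. Suppose that $\beta\neq0$. We construct a
symmetry from $\beta$.

The forms $\omega$ and $\omega'$ come from surfaces, so they are integrable.
For $\eta\in\cW_j$, the operator $L_\eta$ thus preserves $F\omega$, $F\omega'$
and $\Omega_{j-1}$. Writing $L_\eta\omega=\lambda(\eta)\omega$ and comparing
components, we get
\begin{equation}\label{beta}
L_\eta\beta=\lambda(\eta)\,\beta .
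\end{equation}
Choose $\zeta\in\cW_{j-1}$ with $\omega(\zeta)=1$. Then
$\omega([\eta,\zeta])=-\lambda(\eta)$. Since $\cW_j=\cW_{j-1}\cap\ker\omega$,
\begin{equation}\label{zeta}
[\eta,\zeta]\equiv-\lambda(\eta)\,\zeta\pmod{\cW_j}.
\end{equation}

Let $F'$ be the fraction field of the symmetric algebra of the $F$-vector space
$\Omega_{j-1}$. It is finitely generated, and each $\gamma\in\Omega_{j-1}$
defines an element $\hat\gamma\in F'$. Each $\theta\in\cW_{j-1}$ extends to a
derivation $\hat\theta$ of $F'$ by the rule
$\hat\theta(\hat\gamma)=\widehat{L_\theta\gamma}$. This extension (Bott's
partial connection) preserves brackets. It is $F$-linear in $\theta$ because
$\gamma(\theta)=0$.

Let $\cW'$ be the $F'$-span of the extensions of the elements of $\cW_j$, and
put $\xi=\hat\beta\,\hat\zeta$. By (\ref{beta}) and (\ref{zeta}),
$[\xi,\cW']\subset\cW'$. But $\omega(\xi)=\hat\beta\neq0$, which contradicts
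Lemma~\ref{Lsym}. Therefore $\omega=a\,\omega'$.

If $K$ were not algebraic over $\C(u_1,u_2)$, the general fibres of $(u_1,u_2)$
on a model of $F$ would have images of positive dimension in the $(x,y)$-plane.
As $\omega$ vanishes on them, these images would be algebraic integral curves
passing through a general point. Darboux's theorem would then give a rational
first integral, which is excluded. So $K$ and $\C(u_1,u_2)$ have the same
algebraic closure, and $u_1,u_2$ define an equivalence. \eop

Now let $y(x)\in\cC(\cS)$ be a transcendental solution of (\ref{ode}). By
Lemma~\ref{Lchain} it lies in a field with a complete chain. There
$\omega\in\Omega_m$ and $dx\notin\Omega_m$, so Lemma~\ref{Lmain} applies. This
finishes the proof of Theorem~\ref{T1}. \eop

The same lemma gives an inequality of Ax--Schanuel type for unsolvable ODEs.

\begin{corollary}
Let $y_1,\dots,y_n$ be transcendental solutions of ODEs for which (\ref{S}) has
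no rational solution, and let $t_1,\dots,t_n$ be non-constant functions of $x$.
Then
\[
F=\C\big(t_1,y_1(t_1),\dots,t_n,y_n(t_n)\big)
\]
has transcendence degree at least $n+1$, unless two of the pairs
$(t_i,y_i(t_i))$ are related by an equivalence between their ODEs.
\end{corollary}

\pf The $n$ forms $\omega_i\in\Omega_F$ vanish on $d/dx$ and the $dt_i$ do not.
If the transcendence degree is at most $n$, some $\omega_i$ is therefore in the
span of the others. Apply Lemma~\ref{Lmain} to the chain formed by the
others. \eop

\subsection{Examples}

1. For a Riccati ODE, $\Psi_{yyy}=0$ and $S=0$ solves (\ref{S}). For any ODE
with a non-trivial symmetry $[a(x),\ b(x)y+c(x)]$, all the $y$-derivatives of
the characteristic lie in $K(a,b,c)$, so (iv) holds. The same argument covers
every ansatz that is algebraic over $K$ and finitely many arbitrary functions
of $x$.

\medskip\noindent
2. For the Abel ODE $y'=1/(x^2+y)$, equation (\ref{S}) has the solution
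\[
S=2y+\frac{2x}{x^2+y}-\frac{3}{2\,(x^2+y)^2}.
\]
The closed form is implicit: $u'(y)+x\,u(y)=0$, where $u''+yu=0$.

\medskip\noindent
3. {\it No solution of $y'=y^3+x$ has a closed form.} Suppose first that an
algebraic solution exists, with $n$ conjugate branches. Let $p\in\C(x)$ be the
sum of their squares. At a finite pole, a branch satisfies
$y^2\sim-1/(2(x-x_0))$, so $p$ has only simple poles, with negative residues.
At infinity, every branch has the form
\[
y=y_0+\frac{1+o(1)}{9\,x\,y_0},\qquad y_0^3=-x .
\]
The terms $y_0^2$ cancel in the rational function $p$, so $p\sim2n/(9x)$. The
sum of the residues would thus be positive, a contradiction.

There are therefore no invariant algebraic curves. A pole of $S$ along a curve
that is not invariant would give a pole of higher order in $v(S)$. Hence a
rational solution of (\ref{S}) must be a polynomial, and it is not zero. Its
leading term $s(x)y^k$ contributes $(k+6)s(x)y^{k+2}$ to (\ref{S}), and nothing
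cancels this term. Theorem~\ref{T1} now gives the claim.

\section{Riccati equations and the determination of $S$}\label{riccati}

System (\ref{lin}) reduces (\ref{ode}) to a Riccati equation as soon as $S$ is
known. Solutions of (\ref{S}) of a given degree can be found by elimination,
or by the algorithm of \cite{CC}. It remains to bound that degree.

\begin{theorem}\label{T2}
From $\Psi\in\overline{\Q}(x,y)$ one can compute a number $B$ with the
following property: if (\ref{S}) has a rational solution, it has one of degree
at most $B$. Consequently, it is decidable whether (\ref{ode}) can be solved in
closed form.
\end{theorem}

\pf We use the standard theory of foliations on surfaces \cite{Br}. Let $\cF$
be the foliation of $\PP^2$ defined by $\omega$, and let $\delta$ be its
degree. Let $X\to\PP^2$ be a Seidenberg reduction of its singularities. Write
$K_\cF$ and $N$ for the canonical and normal bundles of the foliation on $X$.
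Fix a very ample class $H$ on $X$ such that $H$ minus the class of a line is
nef. The surface, these classes, the singular points and their Camacho--Sad
indices are all computable. The letter $c$ denotes constants computable from
them, and its value may change from line to line.

Let $S$ be a rational solution of (\ref{S}), and let $E\subset\PP^2$ be an
irreducible curve. Near a general point of $E$ choose a holomorphic first
integral $\tau$ with $d\tau\neq0$. The function $(S-\{\tau,y\})/\tau_y^2$ is
meromorphic and killed by $v$. Hence
\[
S=q(\tau)\,\tau_y^2+\{\tau,y\},
\]
where $q$ is meromorphic and $q=\{I,\tau\}$ whenever $S=\{I,y\}$. The function
$q(\tau)$ can have a pole along $E$ only if $E$ is invariant. Let $\Delta$ be
the divisor formed by these poles, with their orders.

The vector field $\pa_y$ is holomorphic on $\PP^2$. So $\tau_y$ is holomorphic,
and $\{\tau,y\}$ has at most a double pole along $E$. That pole occurs only
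when $E$ is the line at infinity or a pole of $\Psi$. Therefore
$\deg S\le\deg\Delta+c$, and it suffices to find a solution with
$\deg\Delta\le c$.

We use the structure theorem of Loray, Pereira and Touzet \cite[Thm.~D]{LPT},
which builds on \cite{CS}. It says that a transversely projective foliation on
a projective manifold satisfies at least one of the following:
\begin{itemize}
\item it is defined by a closed rational 1-form on a generically finite cover;
\item it is the pull-back of a Riccati foliation on a ruled surface, by a
dominant rational map;
\item it is the pull-back, by a rational map, of one of the tautological
foliations of a polydisk Shimura modular orbifold.
\end{itemize}
In the first situation there is a Liouvillian first integral. So the four cases
below are exhaustive. We need not know which one holds, since $B$ can be taken
to cover all four.

\case{Case 1: a rational first integral exists}

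The foliation is then given by a morphism $f:X\to\PP^1$ with connected fibres.
Let $d$ be the $H$-degree of a fibre. At a singular point $p$ we have
$f-f(p)=z_1^az_2^b$ in suitable coordinates, and $-a/b$ is the quotient of the
eigenvalues. Hence at most $c$ fibres are reducible, and each has at most $c$
components. Within one fibre the multiplicities differ by a factor at most $c$,
and each component $C$ has $|C^2|\le c$.

Let $C$ be a component of a fibre, with multiplicity $m$ and degree
$e=C\cdot H$. We claim that
\begin{equation}\label{small}
m\,e\le d/2\quad\Longrightarrow\quad e\le 4\,m\,|C^2|\,(K_\cF\cdot H+H^2).
\end{equation}
The proof applies the Hodge index theorem after a base change, in the spirit of
the inequalities of Moriwaki and Zhang for fibred surfaces \cite{Mo,Zh}.

Take a general curve $H$ in its class. Let $Y$ be the normalization of
$X\times_{\PP^1}H$, and let $\pi:Y\to X$ be the projection, of degree $d$. The
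fibration $Y\to H$ has a diagonal section $\sigma$. Near $\sigma$ this
fibration is smooth, and its relative tangent bundle is $\pi^*K_\cF^{-1}$. This
is clear where $f$ is a submersion. Where $H$ crosses a component of
multiplicity $\mu$, we have $f-f(p)=z^\mu$. The fibre product $z^\mu=z'^\mu$ is
then normalized by $\mu$ smooth sheets, and $\sigma$ lies on the sheet $z=z'$.
Thus $\sigma^2=-K_\cF\cdot H$.

Put $Z=\sigma-\pi^*H/d$. Let $V$ be the part of $\pi^*C$ that lies over the $e$
points of $C\cap H$. At each of these points $f|_H$ has local degree $m$, so
$\pi_*V=em\,C$. We obtain
\[
Z^2=-K_\cF\cdot H-\frac{H^2}{d},\qquad
Z\cdot V=e\Big(1-\frac{me}{d}\Big),\qquad V^2=e\,m\,C^2 .
\]
Both $Z$ and $V$ have degree zero on the fibres of $Y\to H$. The intersection
form is negative semi-definite on such classes, so $(Z\cdot V)^2\le Z^2\,V^2$.
This proves (\ref{small}).

Let $X_i=f^{-1}(t_i)$ be the non-reduced fibres, and let $r_i$ be the
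$H$-degree of the support of $X_i$. The divisor of $df$ gives Poincar\'e's
relation \cite{Po}
\begin{equation}\label{poincare}
\sum_i\Big(1-\frac{r_i}{d}\Big)=2-\frac{N\cdot H}{d}.
\end{equation}
An irreducible $X_i$ contributes at least $1/2$, so there are at most $c$
fibres $X_i$.

In each $X_i$ choose a {\it main} component, one that maximizes $me$, and let
$m_i$ be its multiplicity. By (\ref{small}), the other components have degree
at most $c\,m_i$. We also have $r_i\le c\,d/m_i$. Hence
\begin{equation}\label{ri}
\Big|\frac{r_i}{d}-\frac1{m_i}\Big|\le
c\,\min\Big(\frac{m_i}{d},\frac1{m_i}\Big)\le\frac{c}{\sqrt d}.
\end{equation}
There is thus a computable $d_0$ such that
$|\sum(1-1/m_i)-2|<1/42$ whenever $d>d_0$.

If $d\le d_0$, take $S=\{f,y\}$. Its divisor $\Delta$ is supported on the
$X_i$, with coefficients at most $2$, so $\deg\Delta\le c$.

If $d>d_0$, the classical list of orbifold signatures shows that the $m_i>1$
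form one of
\[
(2,2,2,2),\quad(3,3,3),\quad(2,4,4),\quad(2,3,6),\quad(2,2,n),\quad(n,n').
\]
In the last two cases replace $n$ and $n'$ by $\infty$. Call the resulting
numbers $m_i^*$, so that $\sum(1-1/m_i^*)=2$ exactly. When $m_i^*$ is finite it
is at most $6$. In that fibre the components other than the main one have
degree at most $c$, and $|r_i-d/m_i|\le c$. Substituting in (\ref{poincare})
gives $r_i\le c$ for the fibres with $m_i^*=\infty$.

Choose the coordinate on $\PP^1$ so that all the $t_i$ are finite, and take the
first integral
\[
I=\int\prod_i(f-t_i)^{1/m_i^*-1}\,df .
\]
It is a submersion at the general point of each component of a reduced fibre.
The same holds for the main components with finite $m_i^*$. Its Schwarzian is
rational, and $\Delta$ is supported on the remaining components, with
coefficients at most $2$. So $\deg\Delta\le c$.

\case{Case 2: a Liouvillian first integral exists, but no rational one}

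By \cite[Thm.~C]{CLP}, $\cF$ has a transverse affine structure whose polar
divisor has degree at most $\Upsilon$. The constant $\Upsilon$ is computable
from $\delta$ and the reduction of singularities. The structure is given by a
first integral $I$ for which $I_{\tau\tau}/I_\tau$ has these poles. The
Schwarzian $\{I,y\}$ is rational, and $\deg\Delta\le2\Upsilon$.

\medskip
In the last two cases we assume that there is no Liouvillian first integral.

\case{Case 3: pull-back of a Riccati equation}

There are algebraically independent $g,h\in K$ such that, along the leaves, $h$
satisfies a Riccati equation with independent variable $g$ and rational
coefficients. This equation has no algebraic solution, $h=\infty$ included,
since one would give a Liouvillian first integral. We take $I$ to be its usual
first integral, which is a M\"obius function of $h$.

Let $p\in\PP^1$ have local coordinate $t$. A formal M\"obius change
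$h\mapsto Z$ reduces the Riccati equation at $p$ to
\begin{equation}\label{nf}
dZ/dt=r(t)\,Z\qquad\mbox{or}\qquad dZ/dt=1/t ;
\end{equation}
see \cite[Ch.~3]{PuS}. We attach a weight $w_p$ to $p$, as in the canonical
bundle formula for Riccati foliations \cite{Br,CLP}.
\begin{itemize}
\item At an ordinary or regular singular point, the change is defined over
$\C((t))$, and $r=\lambda/t$ in the first normal form. We put $w_p=1-1/m$,
where $m\le\infty$ is the order of the local monodromy.
\item At an irregular point, the change may involve $\sqrt t$. The first normal
form holds, with $r$ of order $-1-\rho$ and $\rho\in\frac12\Z_{>0}$. We put
$w_p=1+\rho$.
\end{itemize}

The number $\chi=\sum w_p-2$ is at least $1/42$. Indeed, if all points are
regular singular and $\chi<1/42$, then $\chi\le0$. The monodromy group is then
virtually abelian, and there is an algebraic solution. If some point is
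irregular and $\chi<1/42$, there are two possibilities. Either it is the only
point of non-zero weight and $\rho\le1$, or $\rho=1/2$ and there is one other
such point, with $m=2$. A double cover reduces the second possibility to the
first. In the first, the adjoint system on the affine line has Euler
characteristic $3-2\rho>0$, by Deligne's index formula \cite{De}. It therefore
has a non-zero rational solution, whose eigenvectors give an algebraic solution
of the Riccati equation.

Let $E\subset\PP^2$ be a curve on which $g=p$, and let $e=\ord_Et$. Let
$\tilde v$ be a generator of $\cF$ at a general point of $E$. We claim that
\begin{equation}\label{order}
\ord_E(\tilde vt)\ge e\,w_p .
\end{equation}
In the completion along $E$, the element $Z$ is neither $0$ nor $\infty$,
because $dg\wedge dh\ne0$. By (\ref{nf}), either $\tilde vZ/Z=r\,\tilde vt$ or
$\tilde vZ=\tilde vt/t$.

If $E$ is invariant, logarithmic derivatives along $\tilde v$ have no pole on
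$E$. Applied to $t$ and to $Z$, this gives (\ref{order}). If $E$ is not
invariant, then $\ord_E(\tilde vt)=e-1$. A derivative along $\tilde v$ has no
residue, and a logarithmic derivative has at most a simple pole. Comparing
polar parts shows that $r=\lambda/t$ and $e\lambda=\ord_EZ\in\Z$. Hence
$m\le e$, and (\ref{order}) holds again.

The restriction of $dg$ to the leaves is a rational section of the canonical
bundle $\mathcal O_{\PP^2}(\delta-1)$ of $\cF$. By (\ref{order}),
\[
\delta-1=\chi\,\deg g+\deg R ,
\]
where $R$ is an effective $\Q$-divisor. Its coefficient on a curve $E$ as above
is $\ord_E(\tilde vt)-e\,w_p$. It follows that
\[
\deg g\le42(\delta-1),\qquad \sum w_p\le\delta+1,\qquad \deg R\le\delta-1 .
\]

On every invariant curve $g$ is constant, since otherwise the curve would give
an algebraic solution. By (\ref{nf}), up to a M\"obius transformation, $I$ is
formally $Z\exp(-\int r\,dt)$ or $Z-\log t$. So $\{I,\tau\}$ has a pole of
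order at most $2+2e\rho$ along $E$, where $\rho=0$ at regular points. If
$w_p\neq0$, this order is at most $4e\,w_p$. If $w_p=0$, the curve occurs in
$R$ with coefficient at least $1$. Therefore
\[
\deg\Delta\le2\deg R+4\deg g\,\sum w_p\le2(\delta-1)+168(\delta^2-1).
\]

\case{Case 4: pull-back from a quotient of the polydisk}

On a Zariski open subset of $X$ we have a multivalued holomorphic map
$(z_1,\dots,z_n)$ to a product of upper half-planes, and $z_1$ is a first
integral. Its monodromy lies in a discrete subgroup of
$\mathrm{PSL}_2(\mathbb R)^n$, and the projections to the factors are Galois
conjugates of each other. As $\cF$ has no rational first integral, we may
assume that $dz_1\wedge dz_2\neq0$. We take $S=\{z_1,y\}$.

{\it Local form.} Let $\Sigma$ be the union of the curves around which the
monodromy is not trivial. A curve that is not invariant by the foliation
$dz_l=0$ is encircled by small loops inside leaves, so it has trivial
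monodromy. Hence $\Sigma$ is invariant by each foliation $dz_l=0$ with $z_l$
non-constant. Since $\cF$ is reduced, $\Sigma$ has normal crossings. The $z_l$
extend holomorphically to the universal cover of $X\setminus\Sigma$.

By the Schwarz lemma and discreteness, each local monodromy has finite order or
is parabolic in every factor. Let $s_1,s_2$ be local coordinates adapted to
$\Sigma$. In the first case $z_l$ is holomorphic in roots of $s_1,s_2$. In the
second case, after a M\"obius transformation,
\[
z_l=a_1\log s_1+a_2\log s_2+\mbox{(holomorphic)}
\]
by the nilpotent orbit theorem \cite{Sc}. In particular, $S$ is rational and
$\Delta$ has coefficients at most $2$. It remains to bound the total degree of
the invariant curves.

{\it Two line bundles.} For $l=1,2$, let $L_l$ be the pull-back by $z_l$ of the
canonical bundle of the half-plane. It extends to a $\Q$-line bundle on $X$. As
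a frame near $\Sigma$ we take the differential of a coordinate in which the
local monodromy is a translation. In the case of finite order we take a power
of the differential of a disk coordinate in which it is a rotation.

The transition functions of a multiple of $L_l$ are then first integrals of
$dz_l=0$. So $L_l$ has degree zero on the invariant curves of that foliation.
Moreover, $c_1(L_l)$ lies in the image in $H^1(X,\Omega^1_X)$ of $H^1$ of the
conormal bundle of that foliation. This image is totally isotropic, because the
wedge product vanishes on a line subsheaf of $\Omega_X^1$. In particular,
$L_l^2=0$.

The hyperbolic metric gives $L_l$ a semipositive curvature current. Its local
potentials are bounded or of the form $-\log\operatorname{Im}z_l$, so its
Lelong numbers vanish and $L_l$ is nef \cite{Dm}. The curvature of $L_1+L_2$ is
strictly positive on an open set, so this bundle is big \cite[Thm.~1.2]{Bo}.
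Hence $L_1\cdot L_2>0$.

{\it The direction of $L_1$ is computable.} The image of $H^1(X,N^*)$ in
$H^1(X,\Omega_X^1)$ is totally isotropic. By the Hodge index theorem, the
rational divisor classes in it form a space of dimension at most one. The
surface $X$ is an explicit blow-up of the plane, so this space is computed by
\v Cech cohomology and linear algebra. If it is zero, Case 4 does not occur.
Otherwise let $\Theta$ be its primitive integral generator with
$\Theta\cdot H>0$. Then $L_1$ is a positive multiple of $\Theta$. Hence
$\Theta\cdot L_2>0$, and $\Theta\cdot E=0$ for every invariant curve $E$.

{\it The number $\Theta\cdot L_2$ is an integer.} A local generator $\tilde v$
of $\cF$ is tangent to $\Sigma$. The local forms above therefore show that a
power of $\tilde v(z_2)$ defines a non-zero holomorphic section of the same
power of $K_\cF\otimes L_2^{-1}$. So
\[
K_\cF\equiv L_2+R,
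\]
where $R$ is an effective $\Q$-divisor with integer coefficients outside
$\Sigma$. It follows that $L_2\cdot H\le K_\cF\cdot H$. Since $\Theta$ is
orthogonal to the components of $\Sigma$, the number $\Theta\cdot L_2$ is an
integer. The class $P=\Theta+L_2$ thus satisfies
\begin{equation}\label{P}
P^2\ge2,\qquad 0<P\cdot H\le c .
\end{equation}

{\it The invariant curves.} Every $\cF$-invariant curve $E$ is also invariant
by $dz_2=0$. We have seen this for $E\subset\Sigma$. Otherwise $z_1$ is
constant on $E$. The monodromy of the smooth part of $E\setminus\Sigma$ then
fixes a point of the first factor. It is therefore abelian, and so is its
conjugate in the second factor. An abelian subgroup of
$\mathrm{PSL}_2(\mathbb R)$ preserves one of the functions $|z|^2$ (in the
disk), $-\operatorname{Im}z$ or $\arg z$, in a suitable coordinate. These
functions are subharmonic and bounded above. Their pull-backs to an algebraic
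curve are constant, so $z_2$ is constant on $E$.

Hence $P\cdot E=0$ for every invariant curve. The intersection form is negative
definite on $P^\perp$. The invariant curves are therefore linearly independent,
and their number is less than the Picard number of $X$. The Camacho--Sad
formula gives $|E^2|\le c$. Project $H$ to $P^\perp$ and apply the
Cauchy--Schwarz inequality there. By (\ref{P}),
\[
(E\cdot H)^2\le|E^2|\,\Big(\frac{(P\cdot H)^2}{P^2}-H^2\Big)\le c .
\]
So $\deg\Delta\le c$, which settles the last case.

\medskip
Finally, the existence of a solution of (\ref{S}) of degree at most $B$ is a
system of polynomial equations and inequations over $\overline{\Q}$. It is
decidable, and it has a solution over $\overline{\Q}$ if it has one over $\C$.
Together with Theorem~\ref{T1}, this proves Theorem~\ref{T2}. \eop

The resulting algorithm has three steps.
\begin{enumerate}
\item Reduce the singularities of the ODE and compute $B$ from the four cases.
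\item Search for a solution $S$ of (\ref{S}) of degree at most $B$.
\item If there is one, return the general solution $w_1/w_2=C$ and the symmetry
$[\xi=0,\ \eta=w_1^2]$, where $w_1,w_2$ are independent solutions of
(\ref{lin}). Otherwise, report that the ODE has transcendental solutions and
that none of them has a closed form.
\end{enumerate}

\section{Conclusions}

For ODEs with a rational right-hand side, solvability in closed form and
solvability by a symmetry of finite type are the same property. By
Theorem~\ref{T1}, both are expressed by the linear equation (\ref{S}). By
Theorem~\ref{T2}, the property is decidable when the coefficients are
algebraic. The linear symmetries of \cite{CK}, the elementary and Liouvillian
integrals of \cite{PS,Si} and the reductions of Abel ODEs to Riccati ones in
\cite{CR} are all instances of it. A negative answer from the algorithm proves
that no method of these kinds can succeed. It also shows that the ODE defines
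new functions, which other first order ODEs can produce only through an
algebraic change of variables.

Regarding related work, Theorem~\ref{T1} extends the results of \cite{Si,Ca}
to single solutions built with composition and implicit definitions.
Theorem~\ref{T2} supplies the bound that \cite{CC} takes as input, and it
removes the restriction in \cite{CLP} to ODEs with a Liouvillian but no
rational first integral. Case~1 follows the advice of Painlev\'e
\cite[pp.~216--217]{Pa}, taken up in \cite{PSv}: when the degree of an
algebraic integral is large, reduce the ODE to quadratures.

Three questions are not settled here. First, an unsolvable ODE may still have
finitely many algebraic solutions, and we do not bound their degrees. Second,
we do not decide whether two unsolvable ODEs are equivalent. Third, ODEs with
transcendental coefficients are outside the scope of Theorem~\ref{T2}. The
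algorithm has not been implemented, and we have made no attempt to keep $B$
small.

\end{document}
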